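\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\avg}{avg}

\title{Random regular graphs of every degree:\\ Eigenvalues and eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $3\le d\le n/2$, we prove that the eigenvalues of the random regular graph $G_{n,d}$ follow the Kesten--McKay law (the semicircle law if $d\to\infty$) on all bulk intervals of length $C\log n/n$, and that all bulk eigenvectors have infinity norm $O(\sqrt{\log n/n})$. Both results extend to the whole spectrum, without loss if $d\ge\log^5n$, and with the loss of a power of $\log\log n$ otherwise. This answers two questions of Tran, Vu and Wang.
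\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $n$ vertices, where $nd$ is even, and let $A$ be its adjacency matrix. We study two problems, with $d$ allowed to depend on $n$ in any way.

\begin{itemize}
\item The distribution of the eigenvalues in short intervals. We reach the length $C\log n/n$ in the bulk for all $3\le d\le n/2$. To our knowledge, nothing close to the length $1/n$ was known for $1\ll d\ll\log^4n$, and the results for other degrees lost higher powers of $\log n$ or a factor $n^{o(1)}$.
\item The infinity norm of the eigenvectors. In the bulk we obtain $O(\sqrt{\log n/n})$, which is the order for a uniformly random unit vector.
\end{itemize}

We use the following notation. For $z$ with $\eta=\im z>0$, put
\[
H=hA,\quad h=\big((d-1)(1-d/n)\big)^{-1/2},\qquad G=(H-z)^{-1},\qquad s=\tfrac1n\tr G .
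\]
The number of eigenvalues of $H$ in an interval $I$ is $N_I$. The semicircle and Kesten--McKay densities are
\[
\rho_{sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+},\qquad
\rho_d(x)=\Big(1+\frac1{d-1}-\frac{x^2}d\Big)^{-1}\rho_{sc}(x).
\]
Their Stieltjes transforms are the root $m$ of $1+zm+m^2=0$ with $|m|<1$, and $m_d=m/(1-m^2/(d-1))$. We write $\one_x$ for a basis vector, $\one$ for the all-ones vector, $\|\cdot\|$ for the Euclidean or operator norm, and $\avg$ for a uniform average. The letters $C,c$ denote positive constants independent of $n$ and $d$, and $n$ is assumed large.

\subsection{The local law}

McKay \cite{McKay} found the limit $\rho_d$ for fixed $d$. Tran, Vu and Wang \cite[Theorem 1.6]{TVW} proved the semicircle law whenever $d\to\infty$, on intervals of length about $d^{-1/10}\log^{1/5}d$. See also \cite{DP,Ge}.

Much shorter intervals have since been reached in two separate ranges. Bauerschmidt, Knowles and Yau \cite{BKY} obtained a length of about $\log^4n/n$ for $d$ between about $\log^4n$ and $n^{2/3}$. He \cite{He} obtained $n^{-1+o(1)}$ for $n^c\le d\le n/2$. For fixed $d$, the length $(\log n)^{C}/n$ is due to Bauerschmidt, Huang and Yau \cite{BHY} when $d$ is large, and to Huang and Yau \cite{HY} for all $d\ge3$. Bulk universality has recently been proved for fixed $d$ \cite{HHW,OAI} and for $\log^{24}n\ll d\le n^{1/2}$ \cite{BH}. It describes the limit law near one energy, whereas we are concerned with bounds that hold at all energies at once.

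Fix $0<\kappa\le1$. For a point or an interval $I$, define
\[
\omega(I)=\begin{cases}1&\text{if }I\subset[-2+\kappa,2-\kappa]\ \text{ or }\ d\ge\log^5n,\\(\log\log n)^b&\text{otherwise,}\end{cases}
\]
where $b$ is a sufficiently large absolute constant.

\begin{thm}[Eigenvalues in short intervals]\label{count}
For any $\delta>0$ and $K\ge3$ there is $C=C(\delta,\kappa,K)$ such that the following holds for $3\le d\le n/2$. With probability $1-O(n^{-1/3})$, every interval $I\subset[-K,K]$ of length at least $C\omega(I)\log n/n$ satisfies
\[
\Big|N_I-n\int_I\rho_d(x)\,dx\Big|\le\delta n|I| .
\]
If $d\to\infty$, one may replace $\rho_d$ by $\rho_{sc}$.
\end{thm}

This follows by a routine smoothing (Appendix \ref{app:count}) from our main result.

\begin{thm}[Local law]\label{law}
For any $\delta>0$ and $K\ge3$ there is $C=C(\delta,\kappa,K)$ such that the following holds for $3\le d\le n/2$. With probability $1-O(n^{-1/3})$,
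\[
|s-m_d|\le\delta\qquad\text{and}\qquad\max_{x,y}|G_{xy}|\le C
\]
for all $z$ with $|\re z|\le K$ and $C\omega(\re z)\log n/n\le\eta\le1$.
\end{thm}

\begin{rem}
On the much longer intervals that it covers, the theorem of \cite{TVW} has an exponentially small failure probability and a relative error bound up to the edge. We do not improve on these two features.
\end{rem}

\subsection{Infinity norm of the eigenvectors}

Tran, Vu and Wang \cite[Questions 1.12 and 1.13]{TVW} asked whether, for $d\ge(1+\epsilon)\log n$, every unit eigenvector of $G_{n,d}$ has infinity norm $o(1)$, or even $n^{-1/2+o(1)}$. In their respective ranges of $d$, the papers above give about $\log^2n/\sqrt n$ \cite{BKY}, $n^{-1/2+o(1)}$ \cite{He} and $(\log n)^C/\sqrt n$ \cite{BHY,HY}. The order $\sqrt{\log n/n}$ is known for some models with independent entries. Examples are the bulk of Wigner matrices \cite{VW} and, by recent work of Henheik and Knowles \cite{HK}, the bulk of $G(n,p)$ with $C\log^2n\le np\le n^{1-c}$.

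\begin{thm}[Infinity norm of eigenvectors]\label{vec}
There is $C=C(\kappa)$ such that the following holds for $3\le d\le n/2$. With probability $1-o(1)$, every unit eigenvector $u$ of $H$, with eigenvalue $\lambda$, satisfies
\[
\|u\|_\infty\le C\sqrt{\frac{\omega(\lambda)\log n}n}.
\]
\end{thm}

Passing to the complement, we get $\|u\|_\infty\le(\log\log n)^{O(1)}\sqrt{\log n/n}$ for all eigenvectors and all $3\le d\le n-4$. So both questions have a positive answer in this range. The natural final statement is the following.

\begin{con}
Theorem \ref{vec} holds with $\omega=1$.
\end{con}

We fall short of it only when $d<\log^5n$ and $|\lambda|>2-\kappa$, and there by a power of $\log\log n$. We do not prove a matching lower bound on $\|u\|_\infty$.

Our proofs exchange the edges leaving a set of vertices with those leaving a second copy of that set. This produces independent signs, and then we average over the position of the copy. Shuffling the neighborhoods of two vertices was used by Cook \cite{Cook} in the singularity problem; like the resampling of \cite{BKY}, it is a form of switching. For small $d$, the idea of resampling the boundary of a neighborhood and comparing $G$ with a tree resolvent comes from \cite{BHY}, and that of an empirical boundary weight from \cite{HY}. Our choice of this weight, and our rule for growing the neighborhood, have counterparts in the work of Huang and Xu \cite{HX}. What saves the extra logarithms is that we control operator norms of blocks of $G$ of dimension about $\log n$, in place of single entries.

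\section{The local law for large degree}

\subsection{Auxiliary lemmas}

We often use the Ward identity $\eta\|Gv\|^2=\im(v^*Gv)$. The next lemma collects Hoeffding's inequality, the Hanson--Wright inequality \cite[Theorems 1.1 and 2.1]{RV} and the matrix Rademacher inequality \cite{Tropp}.

\begin{lem}\label{conc}
Let $\sigma=(\sigma_i)$ be independent uniform signs and let $t\ge\log n$. Fix a complex vector $y$, a complex matrix $M$ and Hermitian $n\times n$ matrices $M_i$. Each of the following holds with probability at least $1-Ce^{-t}$:
\begin{align*}
\Big|\sum\sigma_iy_i\Big|&\le C\sqrt t\,\|y\|,&
|\sigma^TM\sigma-\tr M|&\le C(\sqrt t\,\|M\|_\HS+t\|M\|),\\
\Big\|\sum\sigma_iM_i\Big\|&\le C\sqrt t\,\Big\|\sum M_i^2\Big\|^{1/2},&
\|M\sigma\|&\le C(\|M\|_\HS+\sqrt t\,\|M\|).
\end{align*}
\end{lem}

\begin{lem}\label{stab}
Let $w$ be continuous on a vertical segment in the upper half-plane. Suppose that $|1+zw+w^2|\le\psi$ on the segment and that $|w-m|\le|w-1/m|$ at its top. Then $|w-m|\le3\sqrt\psi$ on the segment.
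\end{lem}

\begin{proof}
The point $w$ is within $\sqrt\psi$ of $m$ or of $1/m$. The distance $|m-1/m|=|z^2-4|^{1/2}$ decreases as we descend. While it exceeds $2\sqrt\psi$, continuity keeps $w$ near $m$. Afterwards the claim follows from the triangle inequality.
\end{proof}

Both parts of the proof of Theorem \ref{law} follow one scheme. We apply Lemma \ref{conc} with $t=C\log n$ to polynomially many sums, with $z$ in a grid of mesh $n^{-20}$. All the resulting inequalities hold together with probability $1-O(1/n)$, and this requires no a priori bound on $G$. The rest is deterministic. We fix $\re z$, decrease $\eta$ from $1$, and show that certain bounds improve themselves. The bounded quantities change by $O(n^{-10})$ between neighboring grid points, and we suppress such errors. Constants may depend on $K$.

\subsection{Proof of Theorem \ref{law} for $d\ge\log^5n$}

Put $k=\log n$, and let $N_x$ be the set of neighbors of $x$. For $x\ne y$ let
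\[
f=(\one_x-\one_y)/\sqrt2,\qquad N=N_x\cup N_y,\qquad S=(N_x\triangle N_y)\setminus\{x,y\}.
\]
Match $S\cap N_x$ with $S\cap N_y$ uniformly at random, into pairs $(a_i,a_i')$. Replacing the edges $xa_i,ya_i'$ by $xa_i',ya_i$ preserves the distribution. Hence, given the unordered pairs and all other edges, the orders of the pairs are independent uniform signs.

The compression of $H$ to $f^\perp$ does not depend on these signs. Let $F$ be its resolvent, extended by $Ff=0$. Put $X=\frac h{\sqrt2}\sum_i(\one_{a_i}-\one_{a_i'})$ and $G_{ff}=f^TGf$. Schur's formula gives
\begin{equation}\label{schur}
F=G-\frac{Gff^TG}{G_{ff}},\qquad Gf=G_{ff}(f-FX),\qquad G_{ff}^{-1}=-hA_{xy}-z-X^TFX .
\end{equation}
Let $v\ne x,y$, and let $\phi(a)$ be any of $F_{av}$, $|F_{av}|^2$, $F_{aa}$, $A_{av}F_{aa}$. By Lemma \ref{conc},
\begin{equation}\label{lin}
\Big|\sum_i\big(\phi(a_i)-\phi(a_i')\big)\Big|\le C\sqrt k\,\Big(\sum_{a\in S}|\phi(a)|^2\Big)^{1/2}.
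\end{equation}
The left side equals $|\sum_{N_x}\phi-\sum_{N_y}\phi|$ up to $2\max|\phi|$. Define
\[
Y_{xv}=\frac1d\sum_{a\in N_x}|G_{av}|^2,\qquad Y=\max_{x,v}Y_{xv},\qquad Q=\frac1d\max_{x,y}\|G_{N_xN_y}\|,\qquad W=Y+Q,
\]
and $\psi(\eta)=1/(n\eta)+k^2/d$. Let $n\eta\ge C_2k$, and assume that at $z$ and at all points above it up to height $1$,
\begin{equation}\label{hyp}
\max_{a,b}|G_{ab}|\le2,\qquad\min_{x\ne y}|G_{ff}|\ge\tfrac12(K+4)^{-2},\qquad W\le C_1\psi .
\end{equation}
We choose $C_1$ and then $C_2$ below. At $\eta=1$ these bounds hold with room to spare, because $\|G\|\le1$ and $\im G_{ff}=\|Gf\|^2\ge\|(H-\bar z)f\|^{-2}$. In Steps 1--3 the constants do not depend on $C_1$ or $C_2$. Put
\[
\beta=\frac1{n\eta}+\frac kd+kW^2 .
\]

\emph{Step 1: off-diagonal entries.} By \eqref{schur} and \eqref{lin}, $|G_{xv}-G_{yv}|\le C|X^TF\one_v|\le C\sqrt{kY}$ for $v\ne x,y$. Average over $y$ and use $G\one=\one/(hd-z)$. This gives
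\begin{equation}\label{off}
|G_{xv}|\le C\sqrt{kY}+C/n\qquad(x\ne v).
\end{equation}

\emph{Step 2: $Y\le C\beta$.} Let $v\ne x,y$. By \eqref{schur} and \eqref{off}, replacing $G$ by $F$ changes $\sqrt{Y_{xv}}$ and $\sqrt{Y_{yv}}$ by $O(\sqrt\beta)$. Apply \eqref{lin} to $\phi=|F_{av}|^2$, noting that $|F_{av}|^4\le C|F_{av}|^2$. We obtain $Y_{xv}\le CY_{yv}+C\beta$. Since $\avg_yY_{yv}=\|G\one_v\|^2/n\le2/(n\eta)$, it follows that $Y_{xv}\le C\beta$ for all $v\ne x$.

Consequently $\|F_{NS}\|_\HS\le Cd\sqrt\beta$. Also $\|F_{NS}\|\le CdW$ by \eqref{schur}. The last inequality of Lemma \ref{conc} now gives $\|(FX)|_N\|^2\le Cd\beta$, so $\|(Gf)|_N\|^2\le Cd\beta$. As $\one_x=\sqrt2f+\one_y$, we get $Y_{xx}\le C\beta$ as well.

\emph{Step 3: the operator norm.} Let $V_x$ be the matrix with columns $\sqrt{\eta/d}\,G\one_a$, $a\in N_x$. Put $\Gamma=\max_x\|V_x\|^2$, and define $V_x^F$ in the same way from $F$. By \eqref{schur} and the Ward identity, $\|V_x-V_x^F\|\le C\sqrt Y$, and the columns of $V_x^F$ have squared norm $O(1/d)$. The same holds for $y$.

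Up to $O(1/d)$, the difference $V_x^FV_x^{F*}-V_y^FV_y^{F*}$ is a signed sum $\sum\sigma_iM_i$ with $\|\sum M_i^2\|\le C(\Gamma+Y)/d$. Lemma \ref{conc} therefore yields
\[
\|V_xV_x^*-V_yV_y^*\|\le C(\sqrt{\beta\Gamma}+\beta).
\]
The matrix $\avg_yV_yV_y^*=\eta GG^*/n$ has norm at most $1/(n\eta)$. Hence $\Gamma\le C\beta$.

Since $\partial_\eta G=iG^2$, we have $Q(\eta)\le1/d+\int_\eta^1\Gamma(t)\,dt/t$. Together with Step 2 and \eqref{hyp}, this gives
\[
W\le C\psi+CC_1^2\Big(\frac k{n\eta}+\frac{k^4}d\Big)\psi .
\]
This is at most $C_1\psi/2$ if we take $C_1$ large and then $C_2$ large.

\emph{Step 4: diagonal entries.} Put $\Psi=\sqrt{k\psi}$. By \eqref{off} the off-diagonal entries of $G$ are $O(\Psi)$, so $F_{ab}=G_{ab}+O(\Psi^2)$ for $a,b\ne x,y$. Apply \eqref{lin} to $F_{aa}$ and to $A_{av}F_{aa}$, and average over $y$. For $v\ne x$ we find
\[
\frac1d\sum_{a\in N_x}G_{aa}=s+O(\Psi),\qquad\frac1d\sum_{a\in N_x\cap N_v}G_{aa}=\frac dn\,s+O(\Psi).
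\]
Therefore $\frac{h^2}2\sum_{a\in S}F_{aa}=s+O(\Psi)$. The Hanson--Wright inequality and the bounds on $F_{NS}$ from Step 2 then give $X^TFX=s+O(\Psi)$. By \eqref{schur},
\[
1+(z+s)\frac{G_{xx}+G_{yy}}2=O(\Psi).
\]
Averaging over $x$ and $y$ gives $1+zs+s^2=O(\Psi)$, and in particular $|z+s|\ge c$. Averaging over $y$ alone then gives $G_{xx}=s+O(\Psi)$.

At $\eta=1$ we have $\im s>0$ and $\im(1/m)\le-1$, so Lemma \ref{stab} applies and $|s-m|\le C\sqrt\Psi$. As $(K+2)^{-1}\le|m|\le1$, the first two bounds in \eqref{hyp} also improve when $C_2$ is large. Thus \eqref{hyp} holds down to $\eta=C_2k/n$. Finally $|m-m_d|\le C/d$, and the theorem follows by increasing $C_2$. \qed

\section{The local law for small degree}

Let $3\le d<\log^5n$. The factor $1-d/n$ only rescales $z$ by $1+o(1)$, so in this section we take $h=(d-1)^{-1/2}$. Set
\[
r=\lfloor10^{-3}\log n\rfloor,\qquad\ell=r/\log_2(d-1),\qquad R=\lceil(\log\log n)^2\rceil .
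\]
Note that $R\log d=o(r)$ and $R=o(\ell)$. We work on the event of the following standard lemma, proved in Appendix \ref{app:geo}.

\begin{lem}\label{geo}
With probability $1-O(n^{-1/3})$, every ball of radius $20\ell$ contains at most one cycle, and all but $\sqrt n$ of these balls are trees.
\end{lem}

\subsection{The tree resolvent}

Define $w_*$ by $s=-1/(z+h^2dw_*)$. We treat two cases together:
\begin{itemize}
\item[(a)] $|\re z|\le2-\kappa$, with $w=m$ and $\Theta=1$;
\item[(b)] $|\re z|\le K$, with $w=w_*$ and $\Theta=R$.
\end{itemize}
We write $X\lesssim Y$ if $|X|\le C\Theta^{C'}Y$, where $C'$ is absolute and $C$ depends only on $\kappa$ and $K$. Put
\[
\zeta=-w-\frac1w,\qquad g=\frac w{1-h^2w^2}=\frac{-1}{\zeta+h^2dw},\qquad\Delta=z-\zeta,\qquad\chi=|w-w_*|+|\Delta| .
\]
Thus $\Delta=0$ in case (a). We will always have $c\le|w|\le1+1/R$, so that $c\le|g|\le C$ and $h|w|\le3/4$.

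Let $A_j$ count the non-backtracking walks of length $j$, and set
\[
P=g\sum_{j=0}^R(-hw)^jA_j,\qquad E=G-P .
\]
The symbol $\approx$ means equality up to $O(e^{-cR})$ in each entry. Such errors, even when multiplied by a power of $\log n$, are smaller than every power of $1/\log n$. They are negligible in all estimates below.

By Lemma \ref{geo}, the entries of $A_j$ are at most $2$ for $j\le R+1$. The recursion for $AA_j$ gives
\begin{equation}\label{rem}
(H-\zeta)P=I+g(-hw)^R(wA_R+hA_{R+1}).
\end{equation}
Hence
\begin{equation}\label{P}
|P_{xy}|\le C,\qquad P(H-\zeta)\approx I,\qquad E(H-\zeta)\approx\Delta G .
\end{equation}

Consider a subgraph in which each component has at most one cycle. Orient it with out-degrees at most one, and use $2|v_xv_y|\le|v_x|^2/h+h|v_y|^2$ on each edge $x\to y$. This shows that the restriction of $H$ to the subgraph has norm at most $2$. For $j\ge1$ we have $h^jA_j=U_j(H/2)-h^2U_{j-2}(H/2)$, where $U_j$ is the Chebyshev polynomial of the second kind and $U_{-1}=0$. Therefore
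\begin{equation}\label{Pnorm}
\|Pv\|\le CR^2\|v\|
\end{equation}
whenever the $R$-neighborhood of the support of $v$ is such a subgraph.

For a directed edge $e$ with tail $u_e$ and head $a_e$, let $\xi_e=\one_{a_e}+hw\one_{u_e}$. For a function $\gamma$ on directed edges, let $\xi(\gamma)=\sum\gamma_e\xi_e$. The \emph{children} of $e$ are the $d-1$ edges that continue it without backtracking. Directly from the definitions,
\begin{equation}\label{push}
\xi_e=-hw\sum_{e'\text{ child of }e}\xi_{e'}+w(H-\zeta)\one_{a_e}.
\end{equation}

A \emph{slot} of a vertex set $U$ is a directed edge from $U$ to its complement. Call $U$ \emph{$t$-closed} if the non-backtracking walks of length at most $t$ that begin with a slot have distinct endpoints, all outside $U$. In $P\xi_e$ all walks that do not continue $e$ cancel, up to the truncation at length $R$. A walk that continues $e$ for $j$ steps has coefficient $w(-hw)^j$. So for slots $e,e'$ of an $(R+1)$-closed set $U$,
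\begin{equation}\label{closed}
(P\xi_e)|_U\approx0,\qquad\xi_e^TP\xi_{e'}\approx w\delta_{ee'} .
\end{equation}

\subsection{Frames}

Number the directed edges leaving each vertex by $\mathbb Z_d$, uniformly and independently. A directed edge is then specified by its tail and its number. Write $e+j$ for the edge with the same tail as $e$ and number larger by $j$, and $\bar e$ for the reversal of $e$. The children of $e$ form the list $(\bar e+1,\dots,\bar e+d-1)$.

From a directed edge $f$, called the \emph{root}, we build an infinite binary tree. Its nodes are lists of directed edges with a common tail.
\begin{itemize}
\item The top node $(f,\dots,f+d-1)$ splits into $(f)$ and $(f+1,\dots,f+d-1)$.
\item Any other node with $t\ge2$ entries splits into two halves, with $\lfloor t/2\rfloor$ and $\lceil t/2\rceil$ entries.
\item A node $(e)$ splits into the two halves of the list of children of $e$. When this split is used, we say that $e$ is \emph{opened}.
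\end{itemize}
As an abstract tree this does not depend on $f$. Each entry of each node is the image of $f$ under a fixed permutation of the directed edges. \emph{So if $f$ is uniformly distributed, then so is each entry.}

A \emph{shape} is a list of at most four finite subtrees. In each of them the top node is present and split, and every node is either split or a leaf. The \emph{size} of a shape is its number of nodes. A \emph{placement} is a choice of a root for each subtree. A placement is a \emph{frame} if the tails of the roots and the heads of the opened edges are all distinct; these form its vertex set. The leaves of a frame partition the directed edges with tail in its vertex set, other than the opened edges and their reversals.

A frame is \emph{closed} if its vertex set is $(R+1)$-closed and each leaf either consists of slots or is a single edge. A \emph{weight} on a frame is a function on directed edges that is constant on each leaf and zero elsewhere. Our control parameter is
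\[
\Lambda=\max|\xi(\gamma)^TE\xi(\gamma')|,
\]
where the maximum is over all frames with at most two roots and size at most $r$, and all weights $\gamma,\gamma'$ of norm one on them.

The vertices of a frame of size at most $2r$ lie within distance $2\ell+1$ of the tails of its roots. In every frame considered below they lie within distance $2\ell+1+R$. By Lemma \ref{geo}, each component of the $4R$-neighborhood of such a frame has at most one cycle, and \eqref{Pnorm} applies.

\subsection{Proof of Theorem \ref{law} for $d<\log^5n$}

The main step is the following lemma.

\begin{lem}\label{key}
Let $\eps=\eps_0\Theta^{-b_0}$, where $b_0$ is a large absolute constant and $\eps_0$ is any sufficiently small constant. With probability $1-O(n^{-1/3})$ the following holds at each grid point with $\eps^{-4}\log n/n\le\eta\le1$. If $\Lambda+\chi\le\eps$ and $|w|\le1+1/R$, then $\max|G_{xy}|\le C$ and $\Lambda+\chi\le\eps/2$.
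\end{lem}

At $\eta=1$ we have $|m|^2\le1/2$ and $\|G\|\le1$. For $w=m$ the remainder in \eqref{rem} has columns of norm $O(|m|^R)$, so $G\approx P$. Then $s\approx m_d$ by Lemma \ref{geo}, and so $w_*\approx m$. Hence $\Lambda+\chi\approx0$ in both cases.

Now decrease $\eta$. As long as $\Lambda+\chi\le\eps$, we have $|w|\ge c$ and $|w-m|\le C\sqrt\eps$. This is trivial in case (a). In case (b) it follows from Lemma \ref{stab}, because $1+zw+w^2=w\Delta$. In particular $|w|\le1+1/R$ in both cases. By Lemma \ref{key}, the bound $\Lambda+\chi\le\eps$ therefore persists down to $\eta=\eps^{-4}\log n/n$. Finally $s=g+O(\chi)=m_d+O(\sqrt\eps)$. Taking $\eps_0$ small in terms of $\delta$ proves the theorem, with $b=8b_0$. \qed

\subsection{Auxiliary lemmas}

From now on we assume the hypotheses of Lemma \ref{key}, and put
\[
\mu=\eps^{-1/3},\qquad\tau=\frac1{\mu r}.
\]
For a vertex set $U$, let $o(u)$ be the number of slots at $u\in U$. Define
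\[
B=\operatorname{diag}\big(h\sqrt{o(u)}\big),\qquad L=H_{UU}-z-wB^2 .
\]
Let $\Xi$ be the matrix whose column $u$ is $o(u)^{-1/2}\sum\xi_e$, summed over the slots at $u$; the column is zero if $o(u)=0$. For $\varphi$ supported in $U$ we have the exact identity
\begin{equation}\label{LB}
(H-z)\varphi=L\varphi+\Xi B\varphi,\qquad\text{and hence}\qquad G_{U\cdot}=L^{-1}(I_{U\cdot}-B\Xi^TG)
\end{equation}
whenever $L$ is invertible.

For $U=\{x\}$ we have $L=1/g-\Delta$. Put $\xi_x=h\sum_{u_e=x}\xi_e=(H-\zeta)\one_x-\one_x/g$. Applying \eqref{LB} at $x$ and at $y$ gives $|G_{xy}|\le C+C|\xi_x^TG\xi_y|$. Now $|\xi_x^TE\xi_y|\le C\Lambda$ by the definition of $\Lambda$, and $|\xi_x^TP\xi_y|\le C$ by \eqref{P}. This proves the first claim of Lemma \ref{key}:
\begin{equation}\label{bdd}
\max|G_{xy}|\le C .
\end{equation}

Next consider a closed frame with vertex set $U$. For slots $i,j$ write $\cE_{ij}=\xi_i^TE\xi_j$. We also write $\cE_{\Xi j}=\Xi^TE\xi_j$ and $\cE_{\Xi\Xi}=\Xi^TE\Xi$. Split all leaves that consist of slots down to single slots, and call the resulting forest $\hat T$. A function on the slots has \emph{cost} at most $\nu\ge1$ if it is a linear combination of indicators of disjoint nodes of $\hat T$, and these nodes are covered by at most four connected subtrees with at most $\nu r$ nodes in total.

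\begin{lem}\label{cover}
If $\gamma,\gamma'$ have costs at most $\nu,\nu'$, then $|\gamma^T\cE\gamma'|\le C\sqrt{\nu\nu'}\,\eps\|\gamma\|\|\gamma'\|$.
\end{lem}

\begin{proof}
Cut an Euler tour of each covering subtree into segments. This covers the nodes used by $\gamma$ with $O(\nu)$ connected pieces of at most $r/20$ nodes, and splits $\gamma$ into $O(\nu)$ orthogonal parts. Do the same for $\gamma'$.

Take one piece from each family. Extend each piece upward, by $O(\log d)$ nodes, to the point where the tail $u$ of its highest node enters the frame. If $u$ is the head of the opened edge $e$, take $\bar e$ as a new root; this does not change the splitting of the children of $e$. If the two pieces now share a vertex of the graph, their union is connected, and we keep only the higher root. After adding the missing siblings we have a frame of size at most $r$, with at most two roots, on which both parts are weights. The definition of $\Lambda$ and the Cauchy--Schwarz inequality finish the proof.
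\end{proof}

If the frame has size $O(\mu r)$, every weight on it supported on slots has cost $O(\mu)$. This applies in particular to combinations of the columns of $\Xi$, so $\|\cE_{\Xi\Xi}\|\le C\mu\eps$.

\begin{lem}\label{cav}
Consider a closed frame of size $O(\mu r)$. Let $F$ be the resolvent of $H$ with $U$ deleted, and put $Z_{ij}=F_{a_ia_j}-w\delta_{ij}$ for slots $i,j$. Then $\|L^{-1}\|\le CR^2$ and $\|BL^{-1}B\|\lesssim1$. Moreover
\begin{gather}
(G\xi_j)|_U\approx-L^{-1}B\cE_{\Xi j},\qquad G_{UU}\approx L^{-1}+L^{-1}B\cE_{\Xi\Xi}BL^{-1},\label{rho}\\
Z_{ij}\approx\cE_{ij}+\cE_{\Xi i}^T\,\mathcal K\,\cE_{\Xi j}\quad\text{for a matrix $\mathcal K$ with }\|\mathcal K\|\lesssim1.\label{Z}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{P}, \eqref{closed} and \eqref{LB}, $P_{UU}(L+\Delta)\approx I$. So \eqref{Pnorm} bounds the inverses of $L+\Delta$ and of $L$ by $CR^2$. Put $\Pi=BL^{-1}B$. In case (b) we already have $\|\Pi\|\lesssim1$. In case (a) we have $\im m\ge c$ and
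\begin{equation}\label{diss}
|\varphi^*L\varphi|\ge\im m\,\|B\varphi\|^2 .
\end{equation}
Taking $\varphi=L^{-1}Bv$ shows that $\|\Pi\|\le1/\im m$.

By \eqref{closed}, $B\Xi^TP\xi_j\approx\xi_j|_U$. So \eqref{LB} gives the first formula in \eqref{rho}, and applying \eqref{LB} once more gives the second. Schur's formula reads
\[
F_{a_ia_j}=\xi_i^TG\xi_j-(G\xi_i)|_U^T\,G_{UU}^{-1}\,(G\xi_j)|_U .
\]
Since $\|\Pi\cE_{\Xi\Xi}\|\le1/2$, the second formula in \eqref{rho} bounds $\|G_{UU}^{-1}\|$ by a power of $R$. Substituting \eqref{rho} gives \eqref{Z}, with $\mathcal K=-(I+\Pi\cE_{\Xi\Xi})^{-1}\Pi$.
\end{proof}

\begin{lem}\label{red}
On a closed frame of size $O(\mu r)$, let $\gamma,\gamma'$ be weights supported on slots, of norm $\lesssim1$. Let $\varphi,\varphi'$ be supported in $U$, of norm $O(R^2)$. Put $v=\xi(\gamma)+(H-\zeta)\varphi$ and $v'=\xi(\gamma')+(H-\zeta)\varphi'$. Then
\[
v^TEv'-\gamma^T\cE\gamma'-\Delta\,\varphi^T\varphi'\lesssim\mu\eps^2 .
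\]
\end{lem}

\begin{proof}
By \eqref{P}, the left side is $\approx\Delta\big(\varphi^TG\xi(\gamma')+\xi(\gamma)^TG\varphi'+\Delta\varphi^TG\varphi'\big)$. In case (a) this vanishes. In case (b), \eqref{rho} gives $\|(G\xi(\gamma))|_U\|\lesssim\mu\eps$, the same for $\gamma'$, and $\|G_{UU}\|\lesssim1$.
\end{proof}

We now describe the vectors to which the shuffling will be applied. A \emph{test} consists of a shape with at most two roots and size at most $2r$, a set of marked leaves, and two unit weights $\gamma,\gamma'$ supported on the marked leaves. The weights are taken from a fixed $1/4$-net of the unit sphere of such weights. We add one more, the \emph{sibling test}. It has one root $f$ and three leaves, namely $(f)$ and the two halves of $(f+1,\dots,f+d-1)$. Its weights are the normalized indicators of the two halves. There are at most $C^r$ tests.

To \emph{refine} a test, give each entry of a leaf the mass $q=|\gamma|^2+|\gamma'|^2$. As long as some leaf has entries of mass larger than $\tau$, split it. When an edge is opened, each of its children receives $1/(d-1)$ times its mass and $-hw$ times its weights. Call the final weights $\tilde\gamma,\tilde\gamma'$, and let $\cI$ be the set of entries of the final leaves that have positive mass.

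The mass of a node is the total mass of its entries. Each split divides it in a ratio between $1:2$ and $2:1$. Hence the refined shape has size $O(\mu r)$, fewer than $R$ new edges are opened in succession, and
\[
q_i\le\tau,\qquad\sum_{i\in\cI}q_i=2,\qquad|\tilde\gamma_i|^2+|\tilde\gamma_i'|^2\le Cq_i .
\]
A placement of the refined shape is \emph{proper} if it is a closed frame in which $\cI$ consists of slots. If a placement of the original shape is a closed frame with a $3R$-closed vertex set, and the marked leaves consist of slots, then its refinement is proper. Moreover, by \eqref{push},
\begin{equation}\label{refine}
\xi(\gamma)=\xi(\tilde\gamma)+(H-\zeta)\varphi,\qquad\|\varphi\|^2\le CR .
\end{equation}
Here $\varphi$ is supported on the heads of the newly opened edges of nonzero weight.

\begin{lem}[Shuffling lemma]\label{shuf}
Outside an event of probability $O(1/n)$, for every test, every proper placement and every grid point satisfying the hypotheses of Lemma \ref{key},
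\[
\tilde\gamma^T\cE\tilde\gamma'\lesssim\eps^{8/7}+\chi\Big|\sum_i\tilde\gamma_i\tilde\gamma_i'\Big| .
\]
\end{lem}

We shall also need two averages. Take the traces of $(H-z)G=I$ and of $A(H-z)G=A$. They show that the average of $G_{xy}$ is $-hw_*s$ over edges, and $-h^2s(1+zw_*)$ over the ends of non-backtracking walks of length two. Since $s=g+O(\chi)$, it follows that
\begin{align}
\avg_e\xi_e^TG\xi_e&=w+O(\chi),\label{av1}\\
\avg_{e\ne e',\,u_e=u_{e'}}\xi_e^TG\xi_{e'}&=-h^2s\big(1+zw_*+w_*^2-(w-w_*)^2\big).\label{av2}
\end{align}

\subsection{Proof of Lemma \ref{key}}

\emph{The bound on $\chi$.} Place the sibling test at a root $f$ whose tail is the center of a ball of radius $20\ell$ that is a tree. The weights $\tilde\gamma,\tilde\gamma'$ have disjoint supports, and so do the vectors $\varphi,\varphi'$ from \eqref{refine}. Lemmas \ref{red} and \ref{shuf}, with \eqref{closed}, give $\xi(\gamma)^TG\xi(\gamma')\lesssim\eps^{8/7}$. By \eqref{bdd} and Lemma \ref{geo}, the same holds for the average over all $f$.

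Given the graph, this average is a mean of $n$ independent terms, one for the numbering at each vertex. Its expectation is $\sqrt{t_1t_2}$ times \eqref{av2}, where $t_1,t_2\ge(d-1)/3$ are the sizes of the two halves. Only the entries $G_{aa'}$ between neighbors $a,a'$ of a common vertex contribute to its fluctuation. By Hoeffding's inequality, we may assume that it is within $n^{-1/3}\max|G_{xy}|$ of its expectation at every grid point. As $|s|\ge c$, we obtain
\[
1+zw_*+w_*^2\lesssim\eps^{8/7}.
\]
In case (a) the left side is $(w_*-m)(w_*-1/m)$, and $|w_*-1/m|\ge c$. In case (b) it is $w\Delta$. In both cases,
\begin{equation}\label{chi}
\chi\lesssim\eps^{8/7}.
\end{equation}

\emph{The bound on $\Lambda$.} Take a frame and two unit weights $\gamma^0,\gamma^{0\prime}$ as in the definition of $\Lambda$. Suppose that its vertex set is not $3R$-closed. Then one or two walks of length at most $3R$ witness this, and we add their vertices by splitting leaves and opening edges along them. This raises the number of induced edges minus the number of vertices by at least one. That number is at least $-2$ at the start and is never positive, by Lemma \ref{geo}. So after at most two rounds the vertex set $U$ is $3R$-closed.

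At most four entries of leaves now have their heads in $U$, and we split them off as single edges. We have added $O(R\log d)\le r$ nodes, and obtained a closed frame of size at most $2r$.

All but at most eight entries of the original leaves are slots of $U$. Hence $\xi(\gamma^0)=\xi(\gamma^1)+v$. Here $\gamma^1$ is the restriction of $\gamma^0$ to the slots, and $v$ is a bounded vector supported on $O(1)$ vertices of $U$. Put $\varphi=(L+\Delta)^{-1}v\approx(Pv)|_U$. By \eqref{LB},
\[
\xi(\gamma^0)=\xi(\gamma)+(H-\zeta)\varphi,\qquad\gamma_i=\gamma_i^1-h\varphi(u_i).
\]
The function $\gamma$ is a weight on the new frame, supported on slots. We have $\|\varphi\|\le CR^2$ and $\|\gamma\|\le1+\|B\varphi\|\lesssim1$. In case (a) the last bound follows from \eqref{diss}, because $|\varphi^*v|\le C$ by \eqref{P}.

Treat $\gamma^{0\prime}$ in the same way, and mark all leaves that consist of slots. By Lemma \ref{red} and \eqref{chi}, it is enough to bound $\gamma^T\cE\gamma'$ for unit weights on the marked leaves. At the price of a factor $4$, we may take them from the net, so that they form a test. Refine it, and apply \eqref{refine} and Lemmas \ref{red} and \ref{shuf}. Together with \eqref{chi} this gives $\Lambda+\chi\lesssim\eps^{8/7}$. For $b_0$ large and $\eps_0$ small, this is at most $\eps/2$. \qed

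\subsection{Proof of Lemma \ref{shuf}}

Fix a test. We drop the tildes from the refined weights, and put
\[
D=\operatorname{diag}(\sqrt{q_i}),\qquad\alpha=\eps\sqrt{\tau\log\mu}.
\]
Note that $\alpha\sqrt r\le C\eps^{8/7}$ and $1/(n\eta)\le\alpha^2$.

\emph{Step 1: levels and blocks.} Say that $i\in\cI$ has level $p\ge0$ if $2^{-p-1}\tau<q_i\le2^{-p}\tau$. We claim that
\begin{equation}\label{top}
\text{a function on at most $r$ slots of level $p$ has cost }O(p+\log\mu).
\end{equation}
Indeed, the nodes of the unrefined shape, together with the nodes below them of mass at least $1/r$, form a forest with $O(r)$ nodes. Mass grows geometrically on the way up from a slot. So a slot of level $p$ is within $O(p+\log\mu)$ steps of that forest, which proves the claim.

Let $n_p$ be the number of slots of level $p$. They form whole leaves of the refined shape, so with their ancestors they span $O(\mu r+n_p)$ nodes of $\hat T$. Cutting this forest into connected pieces partitions level $p$ into $O(\mu+n_p/r)$ \emph{blocks} $J$. Each block has at most $r$ slots, and functions on it have cost $O(1)$. The blocks depend only on the test, and
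\[
\sum_J\max_{j\in J}q_j\le C\sum_p(\mu+n_p/r)2^{-p}\tau\le C/r .
\]
Consequently, for any matrix $T$ with columns indexed by $\cI$,
\begin{equation}\label{block}
\|TD\|\le Cr^{-1/2}\max_J\|T_{\cdot J}\| .
\end{equation}

\emph{Step 2: the signs.} Take two placements of the refined shape. Write $i\in\cI$ for an entry in the first, and $i'\in\cI'$ for the same entry in the second. Consider the event that together they form a frame with a $1$-closed vertex set $U$, of which all $i$ and $i'$ are slots. On this event we may exchange the reversals of $i$ and $i'$, so that $i$ leads to $a_{i'}$ and $i'$ leads to $a_i$.

These exchanges commute and keep the graph simple. They change neither the event, nor $U$, nor the resolvent $F$ of $H$ with $U$ deleted. Since the numbered graph is uniform, on each orbit the assignments of the heads $\{a_i,a_{i'}\}$ are independent uniform signs. With $Z$ as in Lemma \ref{cav}, Lemma \ref{conc} gives three inequalities. The first is
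\begin{equation}\label{S1}
\Big|\sum_i\gamma_i\gamma_i'(Z_{ii}-Z_{i'i'})\Big|\le C\sqrt{r\tau}\,\max_i|Z_{ii}-Z_{i'i'}| .
\end{equation}
Let $M_{ij}=\gamma_i\gamma_j'(Z_{ij}+Z_{i'j'}-Z_{ij'}-Z_{i'j})$ for $i\ne j$, and $M_{ii}=0$. An exchange only changes the sign of one row and one column of $M$, so
\begin{equation}\label{S2}
\Big|\sum_{i,j}M_{ij}\Big|\le C\big(\sqrt r\,\|M\|_\HS+r\|M\|\big).
\end{equation}

For the third, fix a block $J$ and a vector $\theta$ in a $1/2$-net of the unit sphere of $\mathbb C^J$, placed on the first copy. Put $y_i=|(Z\theta)_i|^2$ and $y_{i'}=|(Z\theta)_{i'}|^2$. Form $I$ from $\cI\setminus J$ by deleting, in each level, the $r$ indices with the largest $y_i+y_{i'}$ (all of them if there are fewer), with ties broken in a fixed order. Removing the largest coefficients of a Rademacher sum is a classical device \cite{MS}. Once we condition on the signs in $J$, the set $I$ does not depend on the remaining signs. Hence
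\begin{equation}\label{S3}
\Big|\sum_{i\in I}q_i(y_i-y_{i'})\Big|\le C\sqrt r\,\Big(\sum_{i\in I}q_i^2(y_i+y_{i'})^2\Big)^{1/2}.
\end{equation}

The number of tests, pairs of placements, blocks, net vectors and grid points is $n^{O(1)}$, with an absolute exponent. The parameter $w$ enters \eqref{S1} and \eqref{S2} only through the weights, and does not enter \eqref{S3}. So a grid in $w$ handles all $|w|\le1+1/R$, up to negligible errors. Thus all these inequalities hold together with probability $1-O(1/n)$, with constants independent of $\eps$. The rest of the proof is deterministic.

Two proper placements are \emph{partners} if together they form a closed frame. By Lemma \ref{geo}, all but a fraction $O(n^{-1/2})$ of all placements are partners of a given proper placement: it suffices that their roots lie at centers of balls that are trees, at distance more than $20\ell$ from the other roots. By \eqref{bdd}, we may therefore average over partners as if each $i'$ were uniformly distributed. By \eqref{closed}, $\cE_{ij'}\approx\xi_i^TG\xi_{j'}$ for partners. By \eqref{Z} and Lemma \ref{cover}, functions $y,y'$ of costs $\nu,\nu'$ on the joint frame satisfy
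\begin{equation}\label{Zcost}
y^T(Z-\cE)y'\lesssim\sqrt{\nu\nu'}\,\mu\eps^2\|y\|\|y'\|,\qquad y^TZy'\lesssim\sqrt{\nu\nu'}\,\eps\|y\|\|y'\| .
\end{equation}

\emph{Step 3: a Ward bound on the slots.} We show that for all partners and all blocks $J$,
\begin{equation}\label{ward}
\|DZ_{\cI J}\|+\|DZ_{\cI'J}\|\lesssim\alpha .
\end{equation}
Fix $\theta$ in the net, and put $Y=\sum_\cI q_iy_i$ and $Y'=\sum_\cI q_iy_{i'}$. By \eqref{top} and \eqref{Zcost}, the sum of $y_i+y_{i'}$ over any $r$ indices of level $p$ is $\lesssim(p+\log\mu)\eps^2$. Summing over $p$, we see that the indices outside $I$ contribute $\lesssim\alpha^2$ to $Y+Y'$. We also see that $q_i(y_i+y_{i'})\lesssim\alpha^2/r$ for $i\in I$. Now \eqref{S3} gives $Y-Y'\lesssim\alpha^2+\alpha\sqrt{Y+Y'}$, and so
\begin{equation}\label{YY}
\sqrt Y-\sqrt{Y'}\lesssim\alpha .
\end{equation}
By \eqref{block} and Lemma \ref{cover}, $\|\cE_{\Xi\cI}D\|$ and $\|\cE_{\Xi\cI'}D\|$ are $O(\eps\sqrt{\mu/r})$. So, by \eqref{Z}, replacing $Z$ by $\cE$ changes $\sqrt Y$ and $\sqrt{Y'}$ by $\lesssim\mu\eps^2/\sqrt r\le\alpha$. After this replacement $Y$ does not depend on the partner. With $\vartheta=\xi(\theta)$, the average of $Y'$ over partners becomes, up to a negligible error, at most
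\[
\frac Cn\|G\vartheta\|^2=\frac C{n\eta}\im(\vartheta^*G\vartheta).
\]
To bound this, write $\bar\vartheta=\xi(\bar\theta)+(\bar w-w)Bv$, where $v$ is supported on the first frame and $\|v\|\le1$. We have $\xi(\bar\theta)^TG\vartheta=w+O(\eps)$ by \eqref{closed} and Lemma \ref{cover}. We have $v^TBG\vartheta\lesssim\sqrt\mu\,\eps$ by \eqref{rho} and the bound on $BL^{-1}B$. Hence the average is $\lesssim1/(n\eta)\le\alpha^2$.

Averaging \eqref{YY} over partners now shows that $\|D\cE_{\cI J}\theta\|\lesssim\alpha$. Applying \eqref{YY} again, we get $\sqrt Y+\sqrt{Y'}\lesssim\alpha$ for \emph{every} partner. Taking the maximum over the net proves \eqref{ward}. By symmetry, \eqref{ward} also holds with $J$ placed on the second copy.

\emph{Step 4: off-diagonal terms.} By \eqref{ward} and \eqref{block},
\[
\|M\|_\HS\lesssim\alpha,\qquad\|M\|\lesssim\alpha/\sqrt r .
\]
Here we used that deleting the diagonal changes the operator norm by $\lesssim\tau\eps\le\alpha/\sqrt r$. So \eqref{S2} gives $\sum M_{ij}\lesssim\eps^{8/7}$. The weights have cost $O(\mu)$. By \eqref{Zcost}, we may therefore replace $Z$ by $\cE$ in this sum with an error $\lesssim\mu^2\eps^2=\eps^{4/3}$.

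Next we average the cross terms over partners. The average of $\xi_{j'}$ is $(1+hw)\one/n$, and $G\one=\one/(hd-z)$. Thus
\[
\Big|\avg\sum_{i,j}\gamma_i\gamma_j'\,\xi_i^TG\xi_{j'}\Big|\le\frac{C|\cI|}{n|hd-z|}\le\frac{Cd\mu r}{n|hd-z|}.
\]
If $hd\ge K+1$, this is negligible. Otherwise $d$ is bounded, and it is at most $C\mu r/(n\eta)\le C\mu\eps^4$. The terms with $i=j$, which are absent from $M$, satisfy $\avg|\xi_i^TG\xi_{i'}|\le C/\sqrt{n\eta}$ by the Ward identity and \eqref{bdd}. The other cross term is handled in the same way.

For a proper placement $\mathbf f$, put $\Omega(\mathbf f)=\sum_{i\ne j}\gamma_i\gamma_j'\cE_{ij}$. Let $\bar\Omega$ be the average of $\Omega$ over all proper placements. We have shown that
\[
\Omega(\mathbf f)+\bar\Omega\lesssim\eps^{8/7}\qquad\text{for every proper }\mathbf f .
\]
Averaging over $\mathbf f$ gives $\bar\Omega\lesssim\eps^{8/7}$, and therefore $\Omega(\mathbf f)\lesssim\eps^{8/7}$.

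\emph{Step 5: diagonal terms.} By \eqref{S1} and \eqref{Zcost},
\[
\sum_i\gamma_i\gamma_i'(\cE_{ii}-\cE_{i'i'})\lesssim\eps/\sqrt\mu+\mu\eps^2\le2\eps^{8/7}.
\]
By \eqref{closed} and \eqref{av1}, the average of $\cE_{i'i'}$ over partners equals, up to a negligible error, a number that does not depend on $i$ and is $O(\chi)$. Adding the bound on $\Omega(\mathbf f)$ proves the lemma. \qed

\section{Infinity norm of the eigenvectors}

\subsection{Proof of Theorem \ref{vec}}

We use the following known bound on the spectral gap. There is an absolute constant $C$ such that, with probability $1-o(1)$, all eigenvalues of $A$ on $\one^\perp$ are at most $C\sqrt d$ in absolute value. This is proved in \cite{CGJ} for $d=O(n^{2/3})$, and in \cite{TY} for $n^{c}\le d\le n/2$ with any fixed $c>0$.

So for a suitable constant $K$, every unit eigenvector $u$ of $H$ either is constant or has its eigenvalue $\lambda$ in $[-K,K]$. In the first case $\|u\|_\infty=n^{-1/2}$. In the second case, apply Theorem \ref{law} with $\delta=1$ at $z=\lambda+i\eta$, where $\eta=C\omega(\lambda)\log n/n$. By the spectral theorem, for every vertex $x$,
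\[
|u(x)|^2\le\eta\im G_{xx}(\lambda+i\eta)\le\frac{C^2\omega(\lambda)\log n}n .
\]
This proves the theorem. \qed

If $n/2<d\le n-4$, the graph is connected, so each non-constant eigenvector is orthogonal to $\one$. It is then also an eigenvector of the complement, which is a uniform regular graph of degree between $3$ and $n/2$. This justifies the statement made after Theorem \ref{vec}.

\appendix

\section{Proof of Theorem \ref{count}}\label{app:count}

Apply Theorem \ref{law} with the parameters $\delta$, $\kappa/2$ and $K+1$, and take $\eta=C\omega(I)\log n/n$ with the constant given there. Let $\nu$ be either the empirical spectral measure of $H$ or $\rho_d(x)\,dx$. Then $\nu(J)\le C\eta$ for every interval $J$ of length $\eta$ within distance $\kappa/2$ of $I$. For the first measure this follows from the bound on $\im s$, and for the second from $\rho_d\le C$. Put
\[
\phi(x)=\frac1\pi\int_I\frac{\eta\,dy}{(x-y)^2+\eta^2}.
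\]
The integrals of $\phi$ against the two measures are $\frac1\pi\int_I\im s(y+i\eta)\,dy$ and $\frac1\pi\int_I\im m_d(y+i\eta)\,dy$. They differ by at most $\delta|I|/\pi$.

If $x$ is at distance $t$ from the endpoints of $I$, then
\[
|\phi(x)-1_I(x)|\le C\,\frac\eta{\eta+t}\cdot\frac{|I|}{|I|+t}.
\]
Summing over intervals of length $\eta$ gives $\int|\phi-1_I|\,d\nu\le C\eta\log(2+|I|/\eta)+C\eta|I|$. This is at most $\delta|I|/4$ once $|I|/\eta$ exceeds a large constant. The last assertion of the theorem follows from $\sup|\rho_d-\rho_{sc}|=O(1/d)$. \qed

\section{Proof of Lemma \ref{geo}}\label{app:geo}

Condition on $G_{n,d}$ containing a given set of at most $\log^2n$ edges. A further edge $xy$, if present, can be switched with another edge $ab$ into $xa,yb$ in at least $nd/2$ ways that keep the given edges. Each resulting graph arises in at most $d^2$ ways. So $xy$ is present with conditional probability at most $2d/n$. It follows that any given set of $j\le\log^2n$ edges is present with probability at most $(2d/n)^j$. Note also that $(2d)^\ell\le(d-1)^{3\ell}=2^{3r}$.

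A ball of radius $20\ell$ with two cycles contains a connected subgraph of minimum degree at least two, with $j\le80\ell+1$ vertices and $j+1$ edges. There are $O(j^2)$ isomorphism types of such graphs. So their expected number is at most $n^{-1}2^{240r}(\log n)^{O(1)}=O(n^{-1/2})$.

Similarly, the expected number of vertices within distance $20\ell$ of a cycle of length at most $40\ell+1$ is at most $2^{140r}(\log n)^{O(1)}=O(n^{1/8})$. Markov's inequality completes the proof. \qed

\end{document}
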